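# Isospectral manifolds in different cobordism classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed, simply connected, isospectral Riemannian manifolds such that one bounds a compact oriented manifold while the other bounds no compact manifold at all. More generally, any finite list of oriented cobordism classes of equal dimension is represented by mutually isospectral manifolds, once it is multiplied by a power of one fixed non-bounding class. Every genus is inaudible, with the possible exception of the signature, the $\hat A$-genus and their rescalings.

The examples come from an *alternation technique*. We find eight torus actions on $S^{13}$ whose equivariant spectra satisfy a linear relation. This relation allows the fibres of a bundle to be interchanged without changing the spectrum. The characteristic numbers do not satisfy it.

---

How much of a closed Riemannian manifold is encoded in the spectrum of its Laplacian on functions? The heat trace expansion shows that the dimension, the volume and the integrals of infinitely many curvature polynomials are audible. On a surface one of these integrals is the Euler characteristic [MS], so the spectrum decides whether a surface bounds. In higher dimensions the Pontryagin numbers are also integrals of curvature polynomials. It is natural to ask whether they are audible up to the sign of the orientation, and more generally whether the cobordism class is audible.

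The first isospectral pairs, due to Milnor [Mi], Vignéras [V], Ikeda [I] and Sunada [Sun], were locally isometric. These constructions can change the fundamental group; Colantonio and Lauret [CL] recently did so even among spherical space forms. They cannot change Pontryagin numbers, since oriented manifolds of equal volume with a common finite Riemannian covering have the same Pontryagin numbers up to sign. The result closest to ours is Gilkey's [Gi]. He found isospectral spherical space forms which are not *equivariantly* cobordant, a relation that remembers the fundamental group.

Examples with different local geometries began with Gordon [G1] and Szabó [Sz1]. Their torus method led to Schueth's simply connected examples [Sch] and to Gordon's isospectral metrics on spheres [G2]. In these constructions the geometry changes on a fixed manifold or on a principal torus bundle. Szabó [Sz2] also claimed that a homogeneous sphere can be isospectral to an inhomogeneous one. Fürstenau found a gap in that argument, and Arias-Marco and Schueth [AS] proved that the claimed examples are incorrect. Nothing from [Sz2] is used below.

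Sutton [Sut] extended Sunada's method to connected groups, using the subgroups found by Larsen and Pink [LP]. By this route An, Yu and Yu [AYY] obtained isospectral simply connected manifolds of different homotopy types. Their spaces $G/H$ have $\operatorname{rank}H<\operatorname{rank}G$, so all their Pontryagin numbers vanish. To our knowledge no pair of isospectral, non-cobordant manifolds has been published.

### Constructing by the alternation technique

Let $\Omega_*$ be the oriented cobordism ring. A *genus* is a unital ring homomorphism $\varphi:\Omega_*\to\mathbb C$. We call it *exceptional* if there is a constant $c$ such that either $\varphi=c^j\operatorname{sign}$ in every dimension $4j$, or $\varphi=c^j\hat A$ in every dimension $4j$.

A closed oriented manifold $D$ is called a *multiplier* if it has the following property. Let $k\ge1$, and let $N_\omega$, $\omega\in\{0,1\}^k$, be any closed oriented manifolds of a common dimension, possibly disconnected or empty. Then there are closed, connected, simply connected, oriented Riemannian manifolds $M_\omega$ which are mutually isospectral and satisfy
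$$[M_\omega]=[D]^k\,[N_\omega]\quad\text{in }\Omega_* .$$

**Main Theorem 4.4.** *(A) For every non-exceptional genus $\varphi$ there is a multiplier $D$ with $\varphi(D)\ne0$.*

*(B) There is a multiplier with a non-zero Stiefel–Whitney number.*

Taking the $N_\omega$ to be finite sets of points gives the following.

**Corollary.** *Among closed simply connected Riemannian manifolds:*

1. *There is an isospectral pair in which one member bounds a compact oriented manifold and the other bounds no compact manifold.*
2. *For every non-exceptional genus $\varphi$ there is an isospectral pair with $\varphi(M)=0\neq\varphi(M')$.*
3. *There are arbitrarily large isospectral families whose members are pairwise not oriented cobordant, however the orientations are chosen.*

Part 2 covers, for instance, the top Pontryagin number $p_j$, the number $p_1^j$ and all non-degenerate elliptic genera.

The technique is as follows. We take a bundle whose fibre is a product of eight manifolds. The base is symmetric under even permutations of the eight positions. When two fibres are interchanged, the heat trace changes by a sum of $8\times8$ determinants, and these vanish if the equivariant heat traces of the fibres are linearly dependent.

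Turning a linear dependence into an equality by an alternating sum is an idea of Larsen and Pink [LP]. The Fourier decomposition along a torus comes from [G1], and the generating functions go back to [I]. The new ingredients are the linear relation of Section 2 and the proof, in Section 4, that the equivariant genera of the same fibres are linearly independent.

The result has clear limits. The dimensions are large and we make no attempt to reduce them. We do not decide whether the signature, the $\hat A$-genus or the Euler characteristic is audible (Remark 4.5). Nor do we settle the question about homogeneous spheres left open in [AS].

## 1. Torus bundles and their associated fibrations

Let $T$ be a torus. Its characters are written additively, and $e^w$ denotes the function on $T$ belonging to the character $w$.

### The spectrum

Let $T$ act isometrically on a closed Riemannian manifold $F$. Write $h_F(\mu,t)$ for the trace of $e^{-t\Delta}$ on the $\mu$-isotypic subspace of $L^2(F)$.

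Let $P\to B$ be a principal $T$-bundle with connection over a closed Riemannian manifold. We give $M=P\times_TF$ the metric for which the fibres are isometric to $F$, the horizontal spaces are orthogonal to the fibres, and the projection is a Riemannian submersion.

The volume element of $M$ is locally the product of those of $B$ and $F$. Hence $L^2(M)$ is the space of $L^2$ sections of the Hilbert bundle $P\times_TL^2(F)$, and the Dirichlet form of $M$ is the sum of a horizontal and a vertical part.

Choose an orthonormal basis of $L^2(F)$ consisting of joint eigenfunctions of $T$ and $\Delta$. A basis element with character $\mu$ and eigenvalue $\lambda$ spans a parallel subbundle isomorphic to $L_\mu=P\times_\mu\mathbb C$. On its sections the Laplacian of $M$ acts as $\nabla^*\nabla+\lambda$. Let $\theta_\mu(t)$ be the heat trace of $\nabla^*\nabla$ on $L_\mu$. We obtain the following standard formula (cf. [BB]).

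**Proposition 1.1.** *For $t>0$,*
$$\operatorname{Tr}e^{-t\Delta_M}=\sum_\mu\theta_\mu(t)\,h_F(\mu,t).\tag{1.1}$$

All terms are non-negative, so the sum may be rearranged freely.

### The characteristic numbers

Let $K$ be a field and $f(y)=y+f_2y^2+\cdots\in K[[y]]$. Put
$$g=1/f,\qquad Q(y)=y\,g(y).$$
For a complex vector bundle $E$ with Chern roots $r_i$, put $Q(E)=\prod Q(r_i)$. Then $\varphi_f(N)=\langle Q(TN),[N]\rangle$ is a ring homomorphism from the complex cobordism ring to $K$. We use two cases; see [H] and [St].

* **$K=\mathbb C$ and $f$ is odd.** Then $\varphi_f$ depends only on the oriented cobordism class, and every genus arises from a unique odd $f$. The exceptional genera are those with
$$f'=1-\kappa f^2\qquad\text{or}\qquad f''=\kappa f\tag{1.2}$$
for a constant $\kappa$. They equal $\kappa^j\operatorname{sign}$ and $(4\kappa)^j\hat A$, respectively, in dimension $4j$.
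* **$K$ has characteristic $2$.** If $\varphi_f(N)\ne0$, then some Chern number of $N$ is odd. Hence some Stiefel–Whitney number of $N$ is non-zero.

Let $T$ act holomorphically on a compact complex manifold $F$, and let $x_1,\dots,x_n$ be a basis of the characters of $T$. The *equivariant genus* of $F$ is the integral in equivariant cohomology
$$\Phi_F=\int_FQ(TF)\in K[[x_1,\dots,x_n]].$$

For a multi-index $I=(i_1,\dots,i_n)$ let $B_I=\prod_l\mathbb CP^{i_l}$. It carries the $T$-bundle for which $x_l$ gives the hyperplane bundle of the $l$-th factor. Let $E(I,F)$ be the associated bundle with fibre $F$; it is a complex manifold. Integration over the fibre gives
$$\varphi_f(E(I,F))=\text{the coefficient of }x^I\text{ in }\ \Phi_F\prod_lQ(x_l)^{i_l+1}.\tag{1.3}$$

Regard the right side as a linear functional of the series $\Phi_F$. These functionals separate $K[[x]]$: if $x^I$ is a monomial of least degree in a non-zero series, then the $I$-th functional returns its coefficient. This proves the next statement.

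**Proposition 1.2.** *If $\Phi_{F_1},\dots,\Phi_{F_8}$ are linearly independent over $K$, then there are multi-indices $I_1,\dots,I_8$ with*
$$\det\big(\varphi_f(E(I_j,F_i))\big)_{i,j}\ne0 .$$

## 2. Linearly dependent torus actions (alias octets)

Fix an integer $m\ge1$. From now on $T$ is the torus of rank $5+m$ with the basis of characters
$$\alpha,\ \beta,\ \delta,\ \varepsilon,\ \xi,\ z_1,\dots,z_m .$$

### Eight actions on the 13-sphere

Put
$$s_1=\delta,\qquad s_2=0,\qquad s_3=\delta+\varepsilon,\qquad s_4=-\varepsilon,$$
and let $W$ be the set of the eight characters $\alpha+s_i$ and $\beta+s_i$, $1\le i\le4$.

Let $\mathcal O$ be the set of the eight pairs $(i,j)$ in which one index lies in $\{1,2\}$ and the other in $\{3,4\}$. For $(i,j)\in\mathcal O$ let $V_{ij}$ be the $7$-dimensional unitary representation of $T$ with the weights
$$\big(W\setminus\{\alpha+s_i,\ \beta+s_j\}\big)\cup\{\xi\}.\tag{2.1}$$
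Put $\eta_{ij}=(-1)^{i+j}$ if $i<j$, and $\eta_{ij}=-(-1)^{i+j}$ if $i>j$.

For a unitary representation $V$, let $H^{p,q}(V)$ be the space of harmonic polynomials of bidegree $(p,q)$. The space $L^2(S(V))$ of the unit sphere is the orthogonal sum of these spaces.

**Proposition 2.1.** *For all $p,q\geq0$,*
$$\sum_{(i,j)\in\mathcal O}\eta_{ij}\operatorname{char}H^{p,q}(V_{ij})=0 .$$

*Proof.* The polynomials of bidegree $(p,q)$ are the direct sum of $H^{p,q}$ and $|\cdot|^2$ times the polynomials of bidegree $(p-1,q-1)$. Therefore
$$\sum_{p,q}\operatorname{char}H^{p,q}(V)\,u^pv^q=\frac{1-uv}{\prod_wY_w},\qquad Y_w=(1-ue^{-w})(1-ve^{w}),\tag{2.2}$$
where $w$ runs over the weights of $V$.

On a double cover of $T$ introduce
$$a=\alpha+\tfrac\delta2,\qquad b=\beta+\tfrac\delta2,\qquad c=\tfrac\delta2,\qquad d=\tfrac\delta2+\varepsilon .\tag{2.3}$$
The characters $\alpha+s_1,\dots,\alpha+s_4$ are then $a+c,\ a-c,\ a+d,\ a-d$. The same holds with $\beta$ and $b$ in place of $\alpha$ and $a$.

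Direct expansion gives
$$Y_{a+c}-Y_{a-c}=(e^{c}-e^{-c})(ue^{-a}-ve^{a}),$$
which is a function of $c$ times a function of $a$. Consequently
$$(Y_{a+c}-Y_{a-c})(Y_{b+d}-Y_{b-d})=(Y_{a+d}-Y_{a-d})(Y_{b+c}-Y_{b-c}).$$
Multiplied out, this reads
$$\sum_{(i,j)\in\mathcal O}\eta_{ij}\,Y_{\alpha+s_i}Y_{\beta+s_j}=0 .$$
Divide by $Y_\xi\prod_{w\in W}Y_w$ and apply (2.2). ∎

### The fibres

Spheres bound, so they cannot themselves serve as our fibres. We attach to them a manifold which carries characteristic numbers.

Let $Z=(\mathbb CP^2)^m$ with the product of the Fubini–Study metrics. The circle $S^1$ acts on the second homogeneous coordinate of every factor. The torus $T$ acts on the third coordinate of the $l$-th factor through the character $z_l$. With $S^1$ acting on $V_{ij}$ by scalars, define
$$F_{ij}=(S(V_{ij})\times Z)/S^1 .$$

Equivalently, $F_{ij}$ is the fibre product over $\mathbb P(V_{ij})=\mathbb CP^6$ of the $m$ projective bundles
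$$\mathbb P(\mathbb C\oplus\mathcal O(1)\oplus\mathbb C_{z_l}),\qquad 1\le l\le m,\tag{2.4}$$
where $\mathcal O(1)$ is the hyperplane bundle. It is a simply connected complex manifold of complex dimension $6+2m$. We give it the metric of Section 1, using the Hopf bundle with its standard connection. Then $T$ acts holomorphically and isometrically.

The functions on $F_{ij}$ are the $S^1$-invariant functions on $S(V_{ij})\times Z$. Hence
$$L^2(F_{ij})=\bigoplus_{p,q}H^{p,q}(V_{ij})\otimes L^2(Z)_{q-p},$$
where the subscript is the $S^1$-weight. On the $(p,q)$ summand the Laplacian is
$$(p+q)(p+q+12)-(p-q)^2+\Delta_Z .$$
The constant here is the eigenvalue of the horizontal Laplacian of $S^{13}$.

Neither this operator nor the second tensor factor depends on $(i,j)$. Thus Proposition 2.1 yields:

**Proposition 2.2.** *For every character $\mu$ of $T$ and every $t>0$,*
$$\sum_{(i,j)\in\mathcal O}\eta_{ij}\,h_{F_{ij}}(\mu,t)=0 .$$

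We call these eight manifolds the *octet* of order $m$. When the double indices are not needed, we number them $F_1,\dots,F_8$.

## 3. Isospectrality theorems on associated fibrations

### Alternating the fibres

Fix $k\ge1$. The *positions* are the elements of $J=\{1,\dots,k\}\times\{1,\dots,8\}$. The group $(S_8)^k$ permutes them, its $l$-th factor acting on the $l$-th row. Let $\Gamma=(A_8)^k$ be the subgroup of permutations that are even in every row. For a position $\nu=(l,i)$ put $F_\nu=F_i$.

Let $B$ be a closed manifold with principal $T$-bundles $P_\nu$, $\nu\in J$. For $\sigma\in(S_8)^k$ let $M_\sigma(B)$ be the fibre product over $B$ of the bundles
$$P_\nu\times_TF_{\sigma(\nu)},\qquad \nu\in J.$$
If $B$ is Riemannian and the $P_\nu$ have connections, then $M_\sigma(B)$ has the metric of Section 1, applied to the torus $T^J$.

We call $B$ a *symmetric base* if for every $\gamma\in\Gamma$ there is an isometry $\hat\gamma$ of $B$ such that $\hat\gamma^*P_{\gamma(\nu)}\cong P_\nu$ for all $\nu$, as bundles with connection. Nothing is required of the odd permutations.

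A character of $T^J$ is a family $\mu=(\mu_\nu)$. By Proposition 1.1,
$$\operatorname{Tr}e^{-t\Delta_{M_\sigma(B)}}=\sum_\mu\theta_\mu(t)\prod_{\nu\in J}h_{F_{\sigma(\nu)}}(\mu_\nu,t).$$

On a symmetric base $\hat\gamma^*L_\mu\cong L_{\mu\circ\gamma}$, so $\theta_{\mu\circ\gamma}=\theta_\mu$. Averaging over $\Gamma$ therefore turns the heat trace into
$$\frac1{|\Gamma|}\sum_\mu\theta_\mu(t)\prod_{l=1}^k\ \sum_{\rho\in\sigma_lA_8}\ \prod_{i=1}^8h_{F_{\rho(i)}}(\mu_{(l,i)},t).\tag{3.1}$$

The inner sum depends on $\sigma_l$ only through its parity. Its value for even $\sigma_l$ minus its value for odd $\sigma_l$ is
$$\det\big(h_{F_j}(\mu_{(l,i)},t)\big)_{i,j=1}^8 .$$
The columns of this matrix are linearly dependent by Proposition 2.2, so the determinant vanishes. Hence (3.1) does not depend on $\sigma$. Since the heat trace determines the spectrum, we have proved:

**Theorem 3.1.** *Over a symmetric base, the manifolds $M_\sigma(B)$, $\sigma\in(S_8)^k$, are mutually isospectral.*

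### Constructing the symmetric base

For an oriented $B$, the class $[M_\sigma(B)]\in\Omega_*$ depends only on the bordism class of $(B,(P_\nu))$ in $\Omega_*(BT^J)$. The next lemma shows that any such bordism class of large dimension can be symmetrized.

**Lemma 3.2.** *Let $C$ be a closed oriented manifold of dimension $n\ge8k$ with $T$-bundles $P^C_\nu$, $\nu\in J$. There is a connected, simply connected, oriented symmetric base $B$ such that, for all $\sigma$,*
$$[M_\sigma(B)]=\sum_{\gamma\in\Gamma}[M_{\sigma\gamma}(C)].\tag{3.2}$$

*Proof.* We may assume that $C$ is connected and simply connected. Indeed, connected sums and surgeries on circles generating the fundamental group achieve this. The bundles extend over the traces of these surgeries because $BT^J$ is simply connected.

Choose a disc in $C$ and trivializations of the $P^C_\nu$ near it. Choose connections which are trivial there.

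The group $\Gamma$ acts on $S^n\subset\mathbb R^J\oplus\mathbb R^{n+1-8k}$ by permuting coordinates, and it preserves the orientation. Choose a point $x$ with trivial stabilizer and a disc around it whose translates are disjoint. Form the connected sum of $S^n$ with one copy $C_\gamma$ of $C$ at each point $\gamma x$, using the $\gamma$-translate of a fixed gluing map. The result $B$ is simply connected. The group $\Gamma$ acts on it, with $\gamma'$ carrying $C_\gamma$ identically onto $C_{\gamma'\gamma}$. Choose a $\Gamma$-invariant metric.

Define $P_{\gamma(\nu)}$ on $C_\gamma$ to be $P^C_\nu$ with its connection. Extend all bundles and connections trivially over the rest of $S^n$. Then $B$ is a symmetric base.

It is bordant to the disjoint union of the $C_\gamma$ and a sphere with trivial bundles. The sphere contributes $0$ to $[M_\sigma(B)]$, and $C_\gamma$ contributes $[M_{\sigma\gamma}(C)]$. ∎

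## 4. Independence and non-cobordism theorems

It remains to show that the characteristic numbers of an octet satisfy no linear relation, and then to choose the base.

### The equivariant genera of an octet

Let $K,f,g,Q$ be as in Section 1. By the fixed point formula, the equivariant genus of $\mathbb CP^2$ with weights $0,y,z$ is
$$\Psi(y,z)=g(y)g(z)+g(-y)g(z-y)+g(-z)g(y-z)\in K[[y,z]].\tag{4.1}$$
It satisfies
$$\Psi(y,z)=\Psi(z,y)=\Psi(-y,z-y).\tag{4.2}$$
Write $\Psi(y,z)=\sum_n\psi_n(y)z^n$.

Let $y$ be the equivariant first Chern class of $\mathcal O(1)$ on $\mathbb P(V)$. The stable tangent bundle of $\mathbb P(V)$ has Chern roots $y+w$, where $w$ runs over the weights of $V$. Moreover,
$$\int_{\mathbb P(V)}h(y)=\operatorname{Res}\frac{h(y)}{\prod_w(y+w)} .$$
Here $1/(y+w)$ is expanded in ascending powers of $w$, and $\operatorname{Res}$ is the coefficient of $y^{-1}$.

Integrating first over the fibres of (2.4) and then over $\mathbb P(V_{ij})$, we get
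$$\Phi_{F_{ij}}=\operatorname{Res}\Big[G_{ij}\cdot g(y+\xi)\prod_{l=1}^m\Psi(y,z_l)\Big],\tag{4.3}$$
where
$$G_{ij}=\prod_{w\in W\setminus\{\alpha+s_i,\,\beta+s_j\}}g(y+w)\ \in\ K((y))[[\alpha,\beta,\delta,\varepsilon]].$$

### The Independence Theorem

We consider two conditions on $f$.

**(I)** The eight series $f(\alpha+s_i)f(\beta+s_j)$, $(i,j)\in\mathcal O$, are linearly independent over $K$.

**(II)** For some $n$ the series $\psi_n$ is non-zero and $\psi_n(0)=0$.

**Theorem 4.1.** *If $f$ satisfies (I) and (II), then for all large $m$ the equivariant genera of the octet of order $m$ are linearly independent over $K$.*

*Proof.* We have
$$G_{ij}=f(y+\alpha+s_i)\,f(y+\beta+s_j)\prod_{w\in W}g(y+w).$$
The last product is invertible and does not depend on $(i,j)$. Cancel it in a linear relation among the $G_{ij}$ and put $y=0$. Condition (I) then shows that the $G_{ij}$ are linearly independent.

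As there are finitely many, they remain independent after truncation at some total degree $n_0$ in $\alpha,\beta,\delta,\varepsilon$. Let $m\ge n_0+6$.

Suppose that $\sum c_{ij}\Phi_{F_{ij}}=0$ with constants $c_{ij}$ not all zero. Then some monomial in $\alpha,\beta,\delta,\varepsilon$ of degree at most $n_0$ has a non-zero coefficient $H\in K((y))$ in $\sum c_{ij}G_{ij}$. Each $G_{ij}$ is a product of six factors $g(y+w)$, so the order $r$ of $H$ at $y=0$ satisfies
$$r\ge-6-n_0\ge-m .$$

Write $g(y+\xi)=\sum_{l\geq0} g_l(y)\xi^l$. In every characteristic, $g_l$ has the leading term $(-1)^ly^{-l-1}$. Let $\psi_n$ be as in (II), and let $r'\ge1$ be its order.

In the relation $\sum c_{ij}\Phi_{F_{ij}}=0$, take the coefficient of the chosen monomial times $\xi^lz_1^n\cdots z_m^n$. By (4.3),
$$\operatorname{Res}\big[H\,g_l\,\psi_n^m\big]=0\qquad\text{for all }l\ge0 .$$
But $l=r+mr'$ is non-negative, and for this $l$ the series $Hg_l\psi_n^m$ has order exactly $-1$. Its residue is therefore non-zero, a contradiction. ∎

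### The case of a genus

The two conditions single out the two exceptional families: (I) excludes the $\hat A$-genus and (II) excludes the signature.

**Lemma 4.2.** *If $K=\mathbb C$ and the odd series $f$ defines a non-exceptional genus, then (I) and (II) hold.*

*Proof.* Suppose that (I) fails. In the coordinates (2.3) the eight series are
$$f(a\pm c)f(b\pm d)\qquad\text{and}\qquad f(a\pm d)f(b\pm c).$$
Put $f_\pm(a,c)=f(a+c)\pm f(a-c)$. These series are non-zero; $f_+$ is even in $c$ and $f_-$ is odd in $c$.

Splitting a non-trivial linear relation according to the parities in $c$ and $d$, we find signs $u,v$ and a constant $\lambda$ with
$$f_u(a,c)f_v(b,d)=\lambda\,f_v(a,d)f_u(b,c).$$
Take the coefficient of a monomial in $b,d$ which occurs in $f_v(b,d)$. This shows that $f_u(a,c)$ is a series in $a$ times a series in $c$. Hence its Taylor coefficients with respect to $c$ are proportional.

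For $u=+$ this gives $f''=\kappa f$. For $u=-$ it gives $f'''=\kappa f'$, and again $f''=\kappa f$ because $f$ is odd. By (1.2) the genus is exceptional.

Now suppose that (II) fails. Since $g$ is odd, $\Psi(-y,-z)=\Psi(y,z)$, so $\psi_n$ is an odd series whenever $n$ is odd. These $\psi_n$ must all vanish. Thus $\Psi$ is even in each variable separately, and (4.2) gives $\Psi(y,z)=\Psi(y,z-y)$.

A complex polynomial invariant under $z\mapsto z-y$ does not depend on $z$. Applying this to the homogeneous parts of $\Psi$ and using its symmetry, we see that $\Psi$ is a constant $\kappa$. So (4.1) becomes the classical functional equation of the signature,
$$g(y)\big(g(z)-g(z-y)\big)+g(z)g(z-y)=\kappa .$$
The constant term in $y$ is $g'+g^2=\kappa$, that is, $f'=1-\kappa f^2$. Again the genus is exceptional. ∎

### The case of characteristic two

**Lemma 4.3.** *Let $K=\mathbb F_2(f_2,f_3,\dots)$, where the $f_n$ are independent indeterminates, and let $f=y+\sum_{n\geq 2} f_ny^n$. Then (I) and (II) hold.*

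*Proof.* The binomial coefficient $\binom{4l+n}{n}$ is odd for $0\le n\le3$. So the coefficient of $\alpha^{4l}$ in $f(\alpha+s_i)$ is
$$\sum_{n=0}^3f_{4l+n}\,s_i^n+O(s_i^4).$$

Form the determinant of these coefficients for $1\le l,i\le4$. Its part of degree $6$ in $\delta,\varepsilon$ is
$$\det(f_{4l+n})_{1\le l\le4,\ 0\le n\le3}\cdot\prod_{i<j}(s_j-s_i).$$
This is non-zero, because the $s_i$ are distinct modulo $2$.

Hence the four series $f(\alpha+s_i)$ are linearly independent over the fraction field of $K[[\delta,\varepsilon]]$. The same is true of the four series $f(\beta+s_j)$. Since $\alpha$ and $\beta$ are separate variables, all sixteen products are independent. This proves (I).

For (II), write $Q=1+\sum q_ny^n$. Each $q_n$ is $f_{n+1}$ plus a polynomial in $f_2,\dots,f_n$, so the $q_n$ are algebraically independent.

By (4.2), the linear part of $\Psi$ has the form $\lambda(y+z)$ and also equals $\lambda z$. Hence it vanishes, and $\psi_1(0)=0$.

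The quadratic part of $\Psi$ is a polynomial in $q_1,\dots,q_4$. By (4.1), the coefficient of the monomial $q_4$ in it is, in characteristic $2$,
$$\frac{(y+z)^5+y^5+z^5}{yz(y+z)}=y^2+yz+z^2 .$$
So $yz$ occurs in $\Psi$, and $\psi_1\ne0$. ∎

### Choosing the base

We now combine the isospectrality theorem with the independence theorem.

**Main Theorem 4.4.** *(A) For every non-exceptional genus $\varphi$ there is a multiplier $D$ with $\varphi(D)\ne0$.*

*(B) There is a multiplier with a non-zero Stiefel–Whitney number.*

*Proof.* For (A) let $f$ be the series of $\varphi$, and for (B) let $f$ be the series of Lemma 4.3. By Lemmas 4.2 and 4.3, Theorem 4.1 and Proposition 1.2, there are an octet $F_1,\dots,F_8$ and multi-indices $I_1,\dots,I_8$ such that the class
$$\mathfrak d=\det\big([E(I_j,F_i)]\big)_{i,j}$$
in the complex cobordism ring satisfies $\varphi_f(\mathfrak d)\ne0$. This class is homogeneous, because the $F_i$ have equal dimensions.

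Let $D$ represent $\mathfrak d^8$. Then $\varphi_f(D)\ne0$, and in case (B) it follows that $D$ has a non-zero Stiefel–Whitney number. We show that $D$ is a multiplier. From now on all classes are taken in $\Omega_*$.

Let the even-dimensional manifold $C_{ij}$ represent the cofactor of $[E(I_j,F_i)]$ in the determinant $\mathfrak d$. Put
$$X_i=\bigsqcup_{j=1}^8C_{ij}\times B_{I_j},$$
with the $T$-bundle pulled back from the $B_{I_j}$. All the $X_i$ have the same positive even dimension. By the cofactor expansion, the associated bundle over $X_i$ with fibre $F_{i'}$ has the class
$$\sum_j[C_{ij}]\,[E(I_j,F_{i'})]=\begin{cases}\mathfrak d,&i'=i,\\0,&i'\ne i.\end{cases}\tag{4.4}$$

Now let $k$ and the manifolds $N_\omega$ be given. Fix a transposition $\tau\in S_8$ and put
$$\tau^\omega=(\tau^{\omega_1},\dots,\tau^{\omega_k})\in(S_8)^k .$$
These $2^k$ elements represent the cosets of $\Gamma$. For a position $\nu=(l,i)$ write $X_\nu=X_i$, and define
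$$C=\bigsqcup_{\omega}\ N_\omega\times\prod_{\nu\in J}X_{\tau^\omega(\nu)} .$$
On each component let $P^C_\nu$ be pulled back from the factor in position $\nu$. The dimension of $C$ is at least $8k$.

By (4.4), for $\rho\in(S_8)^k$,
$$[M_\rho(C)]=\begin{cases}\mathfrak d^{8k}\,[N_\omega],&\rho=\tau^\omega,\\0,&\rho\text{ is none of the }\tau^\omega.\end{cases}\tag{4.5}$$
No signs occur, since every factor other than $N_\omega$ has even dimension.

Let $B$ be the symmetric base obtained from $C$ by Lemma 3.2, and put $M_\omega=M_{\tau^\omega}(B)$. These manifolds are connected and simply connected, because the base and the fibres are. They are mutually isospectral by Theorem 3.1.

The coset $\tau^\omega\Gamma$ contains exactly one of the chosen representatives, namely $\tau^\omega$. So (3.2) and (4.5) give
$$[M_\omega]=\mathfrak d^{8k}[N_\omega]=[D]^k[N_\omega].\qquad∎$$

To obtain parts 1 and 2 of the Corollary, take $k=1$, $N_0=\emptyset$ and $N_1$ a point, with $D$ from (B) and (A) respectively. For part 3, take $D$ from (A) and let the $N_\omega$ consist of $1,2,\dots,2^k$ positively oriented points. The numbers $|\varphi(M_\omega)|$ are then distinct.

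**Remark 4.5.** The exceptions in (A) are the exact limit of this construction.

If $f''=\kappa f$, then $f(a+c)-f(a-c)=2f'(a)f(c)$. The computation of Proposition 2.1 then applies to $f$ and gives $\sum\eta_{ij}\Phi_{F_{ij}}=0$. Hence $\hat A(\mathfrak d)=0$.

The signature is multiplicative in the fibrations $E(I_j,F_i)$ [CHS], so the matrix of their signatures has rank at most one. Hence $\operatorname{sign}(\mathfrak d)=0$.

Finally, the $M_\omega$ have the same base and the same fibre up to the order of its factors, so they have the same Euler characteristic.

Thus the three numbers which escape the method are the indices of the Dirac, signature and de Rham operators, the first taken formally on non-spin manifolds. We do not know whether the spectrum on functions determines any of them, up to orientation, in all dimensions.
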